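\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=2.6em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
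\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\Xt}{\widetilde X}
\newcommand{\eps}{\varepsilon}

\title{Perfectoid Torsors with Degenerate Geometric Sen Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact $p$-adic Lie group. We show that a profinite \'etale $G$-torsor over a smooth rigid curve over $\Cp$ is a perfectoid object of the pro-\'etale site if and only if it is nowhere locally a pullback along a ramified map $t\mapsto t^e$. An equivalent condition is that the torsor separates analytic arcs. In every dimension this condition is necessary for perfectoidness, and it is sufficient when $\Lie G$ is abelian. We also obtain the generic surjectivity of the Sen map conjectured by Qiu and Yu, with sharp bounds on all degeneracy loci.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

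\section{Introduction}

\subsection{Arithmetic motivation}
By Sen's work \cite{Sen}, a $p$-adic Lie extension of a finite extension of $\Qp$ has perfectoid completion exactly when its Sen operator is nonzero. Now let $X/\Cp$ be a smooth rigid space and $\Xt\to X$ a profinite \'etale torsor under a compact $p$-adic Lie group $G$. Pan \cite{Pan} and Rodr\'\i guez Camargo \cite{RC} attach to it the geometric Sen map
\[
 \theta_{\Xt}:\Oh_X\otimes_{\Qp}\mathfrak g_\pi^\vee\longrightarrow\Oh_X\otimes_{\OO_X}\Omega^1_X(-1),
\]
where $\mathfrak g_\pi^\vee$ is the coadjoint local system. Conjecture~3.3.5 of \cite{RC} predicted that $\Xt$ is perfectoid if and only if $\theta_{\Xt}$ is surjective. Throughout, \emph{perfectoid} has the meaning of \cite[Definition~2.2(3)]{QY}: locally, the completed union of the finite-level rings is perfectoid. This is stronger than representability of the associated diamond.

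For algebraic varieties, He \cite{He} deduced pointwise perfectoidness from surjectivity. Bellovin, Cai and Howe \cite{BCH} proved the conjecture for abelian varieties. Qiu and Yu \cite{QY} found a perfectoid torsor over a disc whose Sen map has a zero. They proved that the Sen map of a perfectoid torsor over a curve is generically surjective, and conjectured this in all dimensions.

These results do not say which degenerations a perfectoid torsor can have. On a small disc, adjoining all $p$-power roots of $1+t^2$ and $1+t^3$ gives a perfectoid tower \cite[Theorem~3.9]{QY}. Adjoining only those of $1+t^2$ does not, although the diamond is representable \cite[Remark~5.5]{BCH}. Both Sen maps have image generated by $t\,dt$, so a criterion must use more than this image.

\subsection{Perfectoid torsors over curves}
\begin{definition}
An \emph{arc} at a classical point $x\in X$ is a germ of a morphism from a disc to $X$ sending $0$ to $x$. Two arcs $\alpha,\beta$ at $x$ are \emph{indistinguishable} if, over some disc around $0$, there is an isomorphism of torsors $\alpha^*\Xt\simeq\beta^*\Xt$ which is the identity on the fibre $\Xt_x$. The torsor \emph{separates arcs} if indistinguishable arcs are equal.
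\end{definition}

Our main result is an exact criterion in dimension one, for every $G$.

\begin{introtheorem}[= Theorem~\ref{thm:curve}]\label{A}
Let $X/\Cp$ be a smooth rigid curve and $\Xt\to X$ a profinite \'etale torsor under a compact $p$-adic Lie group. The following are equivalent.
\begin{enumerate}
\item $\Xt$ is perfectoid.
\item $\Xt$ separates arcs.
\item There is no classical point, with local coordinate $t$, near which $\Xt$ is the pullback of a torsor along $t\mapsto t^e$ for some $e\ge2$.
\end{enumerate}
\end{introtheorem}

Thus the mechanism behind the example of \cite{BCH} is the only obstruction. The theorem contains both the counterexample and the curve theorem of \cite{QY}. The counterexample is pulled back from a toric tower, but no such auxiliary tower is available for a general nonabelian torsor.

We argue as follows at a zero of $\theta_{\Xt}$ of order $m-1$. A period matrix on the Fargues--Fontaine curve shows that each $m$-th root of unity gives either a true symmetry of the torsor, or an approximate symmetry that is broken at finite order by an explicit Kummer class. A failure of perfectoidness gives a trace-compatible system of differential forms with a positive growth exponent at the zero. Its sum over all approximate symmetries grows more slowly. Using the Kummer classes, we remove the terms of this sum until only one is left, which is a contradiction.

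\subsection{Higher dimensions}
\begin{introtheorem}[= Theorems~\ref{thm:nec} and~\ref{thm:ab}]\label{B}
Let $X$ be smooth of any dimension. Every perfectoid $G$-torsor over $X$ separates arcs. The converse holds if $\Lie G$ is abelian and $X$ is quasicompact.
\end{introtheorem}

The proofs use the implication from Sen surjectivity to perfectoidness in a quantitative form, which we prove as Proposition~\ref{prop:chart}. The content of Theorems~\ref{A} and~\ref{B} lies at the points where $\theta_{\Xt}$ degenerates. They suggest the following correction of Rodr\'\i guez Camargo's conjecture.

\begin{conjecture}
A compact $p$-adic Lie torsor over a quasicompact smooth rigid space over $\Cp$ is perfectoid if and only if it separates arcs.
\end{conjecture}

We do not prove sufficiency at degenerate points when $\dim X\ge2$ and $\Lie G$ is nonabelian.

\subsection{Generic surjectivity}
\begin{introtheorem}[= Theorem~\ref{thm:rank} and Corollary~\ref{cor:equal}]\label{C}
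Let $\Xt\to X$ be perfectoid, with $X$ smooth and connected. For every $j$, the locus where $\theta_{\Xt}$ has rank at most $j$ is closed analytic of dimension at most $j$. If $\dim G=\dim X$, then $\theta_{\Xt}$ is surjective everywhere.
\end{introtheorem}

The case $j=\dim X-1$ is \cite[Conjecture~1.2]{QY}. Powers of the example of \cite{QY} attain all the bounds. For $G=\Zp^{\dim X}$, the last assertion is a result of Chen, Li, Qiu and Yang announced in \cite{QY}.

\medskip\noindent\textbf{Notation and conventions.}
We normalize $|p|=p^{-1}$ and write $\lg$ for the real logarithm to base $p$. Radii lie in $p^{\mathbb Q}$. Functions carry the supremum norm, and matrices the maximum of the norms of their entries. The closed unit disc is $\DD$, with coordinate $t$, and the unit circle is $\TT$, with coordinate $T$. A form $f\,dt$ on $\DD$ has norm $|f|$. We fix a compatible system $\eps=(\eps_n)$ of primitive $p^n$-th roots of unity and drop Tate twists. The Kummer character of a unit $u$ is $\kappa_u:\pi_1\to\Zp$. We put $G_N=1+p^NM_r(\Zp)$. An \emph{integral form} is a linear map $M_r(\Zp)\to\Zp$, extended linearly. A \emph{Berkovich neighbourhood} of a rank-one point of an affinoid is a rational subset that is a neighbourhood in the Berkovich spectrum. It contains all specializations of the point.

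\medskip\noindent\textbf{Sources of the methods.}
Lemma~\ref{lem:descent} is the Tate--Sen method \cite{BC}, and the linearization in Lemma~\ref{lem:kummer} follows Sen's idea \cite{Sen}. Lemma~\ref{lem:trace} adapts the construction of Frobenius antecedents \cite{CD}. Lemma~\ref{lem:gleason} is a two-point version of the derivation argument of \cite{BCH}. The connection in Section~\ref{sec:period} is that of a relative $(\varphi,\Gamma)$-module; compare \cite{KL2,Ked,ALRS}. The description of the different by derivations is as in \cite{CTT}. Lemma~\ref{lem:interp} is a quantitative relative of the surjectivity theorems in \cite{FdM} and \cite[Theorem~7.4]{BS}.

\section{Perfectoid towers and Sen theory on a disc}
This section collects the standard facts we use. It then compares the Sen map on a disc with the radii on which the finite levels split.

\subsection{Reminders on perfectoid towers}
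A tower over an affinoid is \emph{affinoid perfectoid} if the completed union of its rings of functions is perfectoid. A torsor is \emph{perfectoid} if this holds over an affinoid covering of some finite level. It is \emph{diamondian perfectoid} if its diamond is a perfectoid space. A \emph{toric chart} is a map $V\to\TT^d$ composed of rational localizations and finite \'etale maps. Its Kummer tower is affinoid perfectoid. If $V$ is connected, so is the universal profinite \'etale cover $V^u$.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item A uniform Banach $\Cp$-algebra $R$ is perfectoid if, for some $\delta>0$, every $f\in R^\circ$ satisfies $|g^p-f|\le p^{-\delta}$ for some $g\in R^\circ$. One may then take $\delta=1$.
\item Rational localizations and profinite \'etale covers of affinoid perfectoid towers are affinoid perfectoid, and $\OO^+$ is almost acyclic on them. A finite Galois cover of a perfectoid algebra has elements of trace $1$ and norm arbitrarily close to $1$ \cite[Theorems~6.3, 7.9]{Sch12}, \cite[\S4]{Sch13}.
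\item Let $R$ be perfectoid, $f\in R$ and $k\ge0$. There is $h\in R$ with compatible $p$-power roots such that $|h-f|\le p^{-1/2}\max(|f|,p^{-k})$ at every point. For $\varpi\in\Cp^\times$, the completion of $R^\circ[(h/\varpi)^{1/p^\infty}]$ is almost equal to $\OO^+(\{|h|\le|\varpi|\})$ \cite[Corollary~6.7, Lemma~6.4]{Sch12}.
\item The invariants of a perfectoid algebra under a finite group are perfectoid \cite[Theorem~3.3.25]{KL2}. Hence a tower is affinoid perfectoid if it becomes so on a finite \'etale cover.
\item An \'etale map of affinoids is composed of rational localizations and finite \'etale maps on some Berkovich neighbourhood of any rank-one point $x$.
\end{enumerate}
For (P5), \cite[Proposition~3.1.4]{dJvdP} reduces us to an open immersion $U\subset W$. Approximate affinoid generators $b_i$ of $\OO(U)$ at $x$ by fractions $a_i$ from $\OO(W)$. Shrink $W$ until the $a_i$ are regular and $|b_i-a_i|<1$ on $U$. Then $U$ has topologically nilpotent generators over $\{|a_i|\le1\}$. So it is finite over this rational subset, hence open and closed in it.

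By Ado's theorem and induction of representations, $G$ embeds in some $\GL_r(\Zp)$. Locally the torsor is thus given by a representation $\rho:\pi_1(X)\to\GL_r(\Zp)$. Arcs $\alpha,\beta$ are indistinguishable exactly when $\alpha^*\rho=\beta^*\rho$ on a small disc based at $0$. To prove perfectoidness we may enlarge the structure group. Indeed, each level of the old tower is open and closed in a level of the new one, so (P1) passes to the old tower.

\subsection{The Sen matrix and Kummer characters}
We write $\Theta$ for the Higgs field of $\rho$ in the tautological basis. It is a matrix of $1$-forms with coefficients in $\Oh$, on $V^u$ or on the torsor. Its entries generate the image of $\theta_{\Xt}$. It commutes with pullback and satisfies $\Theta\wedge\Theta=0$ \cite[Theorems~3.3.2, 3.3.4]{RC}. The Sen map of $\kappa_u$ is $\dlog u$.

We also need period rings \cite{KL1,FS}. For a perfectoid $\Cp$-algebra $R$ and $b>0$, put $|\sum p^n[a_n]|_b=\max p^{-n}|a_n|^b$ on $W(R^{\flat\circ})[1/p,1/[p^\flat]]$. Let $b_0=2/(p+1)$, so that $b_0<1<pb_0$. Let $B_1(R)$, $B_2(R)$ and $B(R)$ be the completions for $|\cdot|_{b_0}$, for $|\cdot|_{pb_0}$ and for their maximum. Then $B(R)$ embeds isometrically in $B^\partial(R)=B_1(R)\times B_2(R)$. Put
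\[
 \Delta:B^\partial(R)\to B_1(R),\qquad\Delta(f_1,f_2)=\varphi(f_2)-f_1.
\]
The period $\tau=\log[\eps]$ is a unit of $B^\partial(\Cp)$, and $B(R)/\tau=R$. We write $\bar f$ for the reduction of $f$ modulo $\tau$. For a complete algebraically closed field $\Omega\supset\Cp$, the sequence
\begin{equation}\label{eq:FF}
 0\to\Qp\to B(\Omega)\xrightarrow{\Delta}B_1(\Omega)\to0
\end{equation}
is exact, since $\Delta$ computes the cohomology of $\OO$ on the Fargues--Fontaine curve \cite[Proposition~II.2.5]{FS}.

In the next three lemmas, $c$ is a sufficiently large integer depending only on $p$. It is fixed afterwards.

\begin{lemma}\label{lem:descent}
Let $\mathcal B$ be $\Oh$ or $B$; in the second case $T$ stands for $[T^\flat]$. Let $\rho:\pi_1(\TT)\to G_L$ with $L\ge c$. There is $P\in\GL_r(\mathcal B(\TT^u))$ with $|P-1|\le p^{c-L}$ such that $U_g=P^{-1}\rho(g)g(P)$ depends only on $\kappa_T(g)$ and has entries in $\mathcal B(\Cp)\langle T^{\pm1}\rangle$.
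\end{lemma}

\begin{proof}
Put $\pi'=\ker\kappa_T$. For each open normal subgroup $\pi''\subset\pi'$, (P2) gives a $\pi''$-invariant $e$ with $\sum_{\pi'/\pi''}g(e)=1$ and $|e|\le p$. For $B$, take such an element $e^\flat$ of norm close to $1$ in the tilt, and divide $[e^\flat]$ by its trace.

Start from $P=1$. Replacing $P$ by $P\sum_{\pi'/\pi''}U_g\,g(e)$ moves $P$ by at most $p\sup_{\pi'}|U_g-1|$. For small $\pi''$ it makes this supremum as small as we wish. In the limit $U$ is trivial on $\pi'$, and its entries lie in the orthogonal sum $\widehat\bigoplus_{a\in\Z[1/p]}\mathcal B(\Cp)T^a$.

Let $\kappa_T(\gamma)=1$. On the part with $a\notin\Z$, the operator $1-\gamma$ is diagonal, with entries $1-[\eps]^a$ or their reductions. These have uniformly bounded inverses: they have no zero on the annulus $b_0\le b\le pb_0$, and the leading Teichm\"uller term dominates when $a$ has large denominator. Let $U'$ be the component of $U_\gamma$ in this part. Replacing $P$ by $P(1+(1-\gamma)^{-1}U')$ multiplies $|U'|$ by $O(p^{-L})$. Iteration gives the result.
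\end{proof}

For $\mathcal B=\Oh$, the construction of the Sen operator \cite[\S2.2]{QY} gives
\begin{equation}\label{eq:sen}
 \Theta=P\log(U_\gamma)P^{-1}\dlog T.
\end{equation}

\begin{lemma}\label{lem:kummer}
Let $\rho:\pi_1(\DD)\to G_L$ with $L\ge c$, let $\lambda$ be an integral form, and let $0\le k\le L$. The character $\lambda(\rho-1)/p^L\bmod p^k$ equals $\kappa_u\bmod p^k$ for some unit $u$ on $\DD$. Every such $u$ satisfies
\[
 |\lambda(\Theta)/p^L-\dlog u|\le p^{c-k}.
\]
\end{lemma}

\begin{proof}
The unit exists because $\operatorname{Pic}\DD=0$. Replace $\rho$ by $\rho\oplus\exp(p^L\kappa_u)$ and subtract the last diagonal entry from $\lambda$. Write $\equiv$ for congruence modulo $p^{L+k-O(1)}$, with constants depending only on $p$. We now have $\lambda(\rho-1)\equiv0$, and must show $\lambda(\Theta)\equiv0$.

This can be checked on the circles $|t|=1$ and $|t-1|=1$, which cover $\DD$. There Lemma~\ref{lem:descent} gives $U_g-1\equiv\rho(g)-1+(g-1)P$. Hence $f=\lambda(P)$ satisfies $(g-1)f\equiv\lambda(U_g-1)$. In particular $(g-1)f\equiv0$ for $g\in\pi'$. Averaging with the elements $e$ of the preceding proof, we may replace $f$ by a congruent $\pi'$-invariant element. The projection onto $\Cp\langle T^{\pm1}\rangle$ then kills $(\gamma-1)f$, so $\lambda(U_\gamma-1)\equiv0$. Finally, $\Theta\equiv(U_\gamma-1)\dlog T$ by \eqref{eq:sen}.
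\end{proof}

\begin{lemma}\label{lem:split}
Let $\rho:\pi_1(\DD)\to G_c$ satisfy $|\Theta|\le p^{-N}$, where $N\in\Z\cup\{\infty\}$. Then $\rho\equiv1\bmod p^{N-c}$ on the disc $|t|\le p^{-1}$.
\end{lemma}

\begin{proof}
Let $c_1$ be a constant for which Lemma~\ref{lem:kummer} holds. Suppose that $\rho\equiv1\bmod p^L$ on a subdisc around $0$, with $c\le L<N-c$, and rescale that subdisc to $\DD$. Each entry of $(\rho-1)/p^L$ gives a unit $u$ with $u(0)=1$ and $|\dlog u|\le p^{-e}$, where $e=\min(N-L,L-c_1)$.

On $|t|\le p^{-\delta}$, integration gives $|\log u|\le p^{-e}\max_i ip^{-i\delta}\le p^{-e}/\delta$. For $\delta=p^{3-e}$ the unit $u$ is therefore a $p$-th power on this disc, and $\rho\equiv1\bmod p^{L+1}$ there. The sum of these $\delta$ over all $L$ is at most $1$ if $c-c_1$ is large.
\end{proof}

\subsection{Normalized traces}
Let $Y$ be an affinoid \'etale over $\TT^d$, and put $Y_n=Y(T_1^{1/p^n},\dots,T_d^{1/p^n})$. Let $R_n:\bigcup_{n'}\OO(Y_{n'})\to\OO(Y_n)$ be the averaging operator. For $a\ge2$, an \emph{$a$-disc} is a map $\DD\to Y$ along which one $T_j$ is a constant multiple of $\exp(p^at)$ and the others are constant. We say that $Y$ has \emph{depth at most $a$} if every classical point is the centre of an $a$-disc in each direction. This holds for large $a$, because the derivations $T_j\partial_j$ of $\OO(Y)$ are bounded.

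\begin{lemma}\label{lem:trace}
If $Y$ has depth at most $a<n$, then $\lg\|R_n\|\le dp^{1+a-n}$.
\end{lemma}

\begin{proof}
Consider the step which extracts the $p$-th root of $T_j^{1/p^i}$, where $i\ge n$. Put $\delta=p^{a-i}$. If $|v-1|\le p^{-\delta}$, then $|v^{p^{i+1}}-1|\le p^{-a}$. So through any classical point $y$ of the cover there is a disc $|v-1|\le p^{-\delta}$ on which $T_j^{1/p^{i+1}}$ is multiplied by $v$. Its points $v\in\mu_p$ are the conjugates of $y$.

A function of norm at most $1$ restricts to $\sum c_k(v-1)^k$ with $|c_k|\le p^{k\delta}$. The number $p^{-1}\sum_{v\in\mu_p}(v-1)^k$ is an integer of valuation at least $k/(p-1)-1$. Thus the average over this step has norm at most $p^{(p-1)\delta}$. Multiply over all $i\ge n$ and all $j$.
\end{proof}

\section{Arcs and generic surjectivity}
Here we prove the necessary conditions for perfectoidness. The dimension and the group are arbitrary.

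\begin{lemma}\label{lem:gleason}
Let $a,b:R\to\Cp$ be continuous characters of a perfectoid $\Cp$-algebra. If $M=\sup_{f\in R^\circ}|a(f)-b(f)|<1$, then $a=b$.
\end{lemma}

\begin{proof}
Writing $f=g^p+ph$ with $g,h\in R^\circ$ gives $M\le\max(M^p,M/p)$.
\end{proof}

\begin{theorem}\label{thm:nec}
A perfectoid torsor separates arcs.
\end{theorem}

\begin{proof}
Let $\alpha,\beta$ be indistinguishable. Lift them through the same point to a finite level and rescale the disc. We may then assume that they map $\DD$ into an affinoid over which the tower $(X_J)$ is affinoid perfectoid, with completion $R$. The isomorphism gives one tower $(\DD_J)$ over $\DD$ and two systems of maps $\alpha_J,\beta_J:\DD_J\to X_J$, which agree on the whole fibre $t=0$.

For $f\in\OO(X_J)^\circ$, the function $(\alpha_J^*f-\beta_J^*f)/t$ is regular. Its norm is attained over $|t|=1$, so is at most $1$. A point of the tower over $t_0$ therefore gives two characters of $R$ with $M\le|t_0|$. By Lemma~\ref{lem:gleason}, $\alpha(t_0)=\beta(t_0)$ whenever $|t_0|<1$.
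\end{proof}

\begin{theorem}\label{thm:rank}
The locus $Z_j$ where $\theta_{\Xt}$ has rank at most $j$ is closed analytic. If $\Xt$ separates arcs or is diamondian perfectoid, then $\dim Z_j\le j$.
\end{theorem}

\begin{proof}
Locally on $X$, and after a finite \'etale cover, Sen descent realizes $\Theta$ as a map of analytic vector bundles $T_X\to\mathcal End(\mathcal P)$; see \cite[Theorem~2.4.4]{RC} and \cite[\S2.2]{QY}. Hence $Z_j$ is closed analytic.

Suppose it has a component of dimension greater than $j$. On a nonempty smooth open $Z$ of this component, the kernel of $T_Z\to\mathcal End(\mathcal P)$ has a nowhere vanishing section. An integral curve of this vector field is a nonconstant arc along which $\Theta=0$. By Lemma~\ref{lem:split}, the torsor is trivial along the arc. So the arc is indistinguishable from a constant arc, and it lifts to the diamond of $\Xt$.

The first conclusion contradicts separation of arcs. If the diamond is perfectoid, we rescale so that the lift maps $\DD$ into an affinoid perfectoid with ring $R$. Elements of $R^\circ$ pull back to $\OO(\DD)^\circ$, so $|f(t_0)-f(0)|\le|t_0|$. By Lemma~\ref{lem:gleason} the arc is constant, again a contradiction.
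\end{proof}

\section{Toric charts and abelian torsors}
We first treat the locus where the Sen map is surjective, in the form needed later. We then complete the proofs of Theorems~\ref{B} and~\ref{C}.

\subsection{A criterion in a toric chart}
\begin{proposition}\label{prop:chart}
There is $k_0=k_0(p,d)$ with the following property. Let $V\to\TT^d$ be a toric chart and $\Xt\to V$ a $G_L$-torsor with $L\ge c$. Write $\Theta=\sum\Theta_j\dlog T_j$ on $\Xt$. Suppose that, for an integer $\nu$ and integral forms $\lambda_1,\dots,\lambda_d$,
\begin{equation}\label{eq:chart}
 |p^{-\nu}\Theta_j|\le p,\qquad|p^{-\nu}\lambda_i(\Theta_j)-\delta_{ij}|\le p^{-k_0}.
\end{equation}
Then $\Xt$ is affinoid perfectoid.
\end{proposition}

\begin{proof}
Put $q=p^2$, $c'=c+2$, $\Gamma_n=p^n\Zp^d$ and
\[
 X_{N,n}=(\Xt/G_{\nu+N})\times_VV_n,\qquad A_{N,n}=\OO(X_{N,n}).
\]
On an $(N+c+1)$-disc of $V$ we have $|\Theta|\le p^{-\nu-N-c}$. By Lemma~\ref{lem:split}, $X_{N,0}$ and $X_{N,N}$ have depth at most $N+c'$ for large $N$.

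\emph{Step 1. There is $j_0=j_0(p,d)$ such that, for large $N$, every $f\in A_{N,N}^\circ$ admits $g\in A_{N,N+j_0}^\circ$ with $|g^q-f|\le p^{-1/2}$.}

The Kummer tower over $X_{N,0}$ is affinoid perfectoid, so some layer contains $g$ with $|g^q-f|\le p^{-1}$. The group $\Gamma_N$ moves $g$ by at most $p^{-1/q}$. Choose $j=j(p,d)$ so large that $\|R_{N+j}\|\le p^{1/(4q)}$ by Lemma~\ref{lem:trace}, and $|\eps_j-1|\ge p^{-1/(4q)}$.

Write $g=\sum_ag_aT^a$, with $a$ running modulo $p^{-N-j}\Z^d$ and $g_a=R_{N+j}(T^{-a}g)$. Applying this formula to $(\gamma-1)g$ for $\gamma\in\Gamma_{N+j}$ gives $|g_a|\le p^{-1/(2q)}$ whenever $a\notin p^{-N-2j}\Z^d$. Discard those terms and put $j_0=2j$.

Let $S(i,\eta)$ be the following assertion, in which $n_1$ is a large integer that stays fixed: for every $n\ge n_1$ there is $e_n\in A_{n+i,n+1}$ of trace $1$ under $\Gamma_n/\Gamma_{n+1}$, with $|e_n|\le p^\eta$.

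\emph{Step 2. $S(1,\eta_0)$ holds for $\eta_0=1/(4q(1+j_0))$.}

Choose $l$ with $dp^{2+c'-l}\le\eta_0/2$, and put $k_0=l+3$. For large $n$ consider the homomorphism
\[
 \xi:G_{\nu+n-l}\times\Gamma_{n-l}\to(\Z/p^{l+1})^d,\qquad\xi_i(g,\gamma)=\frac{p^{-\nu}\lambda_i(g-1)-\gamma_i}{p^{n-l}}.
\]
Let $Y'\to Y''\to X_{n-l,n-l}$ be the covers defined by $\xi$ and by $\xi\bmod p^l$. On an $(n-l+c')$-disc of $X_{n-l,n-l}$, Lemma~\ref{lem:kummer} and \eqref{eq:chart} give $\xi_i=\kappa_u$ with $|\dlog u|\le p^{-k_0}$. Such a unit is a $p^{l+1}$-th power on $|t|\le p^{-1}$. Hence $Y'$ has depth at most $n-l+c'+1$.

By (P2), the Kummer tower of $Y'$ carries an element of norm at most $p^{\eta_0/2}$ and of trace $1$ under $\operatorname{Gal}(Y'/Y'')$. Applying $R_n$ gives such an element on $Y'_n$, of norm at most $p^{\eta_0}$. Pull it back to $X_{n+1,n+1}$. Since $\xi$ identifies $\Gamma_n/\Gamma_{n+1}$ with $\operatorname{Gal}(Y'/Y'')$, we obtain $e_n$.

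\emph{Step 3. Assume $S(i,\eta)$. If $N\ge n\ge n_1$ and $(N+j_0-n)\eta\le1/(4q)$, every $f\in A_{N,n}^\circ$ admits $g'\in A_{N+j_0+i,n}^\circ$ with $|g'^q-f|\le p^{-1/4}$.}

Take $g$ from Step~1. The group $\Gamma_n$ moves it by at most $p^{-1/(2q)}$. The product $e=e_n\cdots e_{N+j_0-1}$ has trace $1$ under $\Gamma_n/\Gamma_{N+j_0}$ and norm at most $p^{1/(4q)}$. So $g'=\Tr(eg)$ satisfies $|g'-g|\le p^{-1/(4q)}$, as required.

\emph{Step 4. Iteration.} Assume $S(i,\eta)$ with $(i+j_0)\eta\le1/(4q)$. Apply Step~3 to $f=\varpi e_n\in A^\circ_{n+i,n+1}$, where $|\varpi|=p^{-\eta}$. The trace $a$ of $g'$ under $\Gamma_n/\Gamma_{n+1}$ satisfies $|a^q-\varpi|\le p^{-1/4}<|\varpi|$. Thus $|a|=p^{-\eta/q}$ everywhere, and $g'/a$ proves $S(2i+j_0,\eta/q)$. The product $(i+j_0)\eta$ has not increased.

Starting from Step~2, we can therefore make $\eta$ arbitrarily small. Step~3 and (P1) now show that $(X_{N,n_1})_N$ is affinoid perfectoid. We conclude by (P4).
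\end{proof}

\begin{corollary}\label{cor:surj}
Let $X$ be affinoid. If $\theta_{\Xt}$ is surjective at a rank-one point $x$, the tower is affinoid perfectoid over a Berkovich neighbourhood of $x$.
\end{corollary}

\begin{proof}
By (P2) and (P4), we may replace $X$ by a Berkovich neighbourhood of a point above $x$ in a finite \'etale cover. So assume that $X$ is connected, that it has a toric chart $(s_1,\dots,s_d)$, and that $\rho$ takes values in $G_L$ with $L>k_0+c$. Choose $y\in X^u$ above $x$. Choose entries $\lambda_i(\Theta)=\sum_ja_{ij}ds_j$, for $1\le i\le d$, maximizing $|\det(a_{ij})(y)|$. At $y$, every entry of $\Theta$ is a combination of these with coefficients of absolute value at most $1$.

The $a_{ij}$ are uniform limits of functions on finite \'etale covers. We can choose these functions with arbitrarily small differential. Indeed, if $|a|\le1$, the equation $b^{p^{2n}}+p^nb=a$ defines a finite \'etale cover, and $a'=b^{p^{2n}}$ satisfies $|a'-a|\le p^{-n}$ and $|da'|\le p^{-n}|da|$. Hence, on a finite \'etale cover, there are functions $f_i=\sum_ja'_{ij}s_j$ with $df_i$ as close to $\lambda_i(\Theta)$ as we wish.

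Put $T_i=\exp(p^{-\nu}f_i)$ with $\nu\ll0$. Then $T$ is \'etale at the image of $y$, and \eqref{eq:chart} holds strictly at $y$. It therefore holds above a Berkovich neighbourhood at some finite level. It is also preserved by conjugation by $G_L$. Apply (P5) and Proposition~\ref{prop:chart}.
\end{proof}

\subsection{Abelian torsors}
\begin{lemma}\label{lem:closed}
The Sen map of a $\Zp$-torsor is a closed analytic $1$-form $\omega$. Suppose that the base is $W\times\DD^n$ with $W$ a smooth affinoid, that $\omega=0$, and that the torsor is trivial on $W\times\{0\}$. Then it is trivial on $W\times\{|z|\le p^{-2}\}$.
\end{lemma}

\begin{proof}
The form is analytic because $\Oh_X$ pushes forward to $\OO_X$ \cite[Corollary~6.19]{Sch13}. On a polydisc the character $\kappa$ of the torsor is $\kappa_{u_k}$ modulo $p^k$, for a unit $u_k$. Lemma~\ref{lem:kummer}, applied to $\exp(p^L\kappa)$ with $L\gg k$ on coordinate discs, gives $\dlog u_k\to\omega$. So $\omega$ is closed.

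For the second assertion, expand a finite-level function $f$ along the section over $W\times\{0\}$ as $\sum h_i$, with $h_i$ homogeneous of degree $i$ in $z$. By Lemma~\ref{lem:split}, the torsor is trivial on each radial disc of radius $p^{-1}$ in a classical fibre. Thus $|h_i|\le p^i|f|$, and the section converges for $|z|\le p^{-2}$.
\end{proof}

\begin{theorem}\label{thm:ab}
Suppose that $X$ is quasicompact, $\Lie G$ is abelian, and $\Xt$ separates arcs. Then $\Xt$ is perfectoid.
\end{theorem}

\begin{proof}
After passing to a finite level, $G=\Zp^r$, and the Sen map consists of closed forms $\omega_1,\dots,\omega_r$. It suffices to work near a point $x$ of an affinoid. Let $W$ be the Zariski closure of $x$, and $e=\dim W$. Apply Theorem~\ref{thm:rank} to the smooth locus of $W$. After shrinking around $x$ and renumbering, $W$ is smooth and $\omega_1,\dots,\omega_e$ restrict to a basis of $\Omega^1_W$. Shrinking again, $W$ has a tubular neighbourhood $U\simeq W\times\DD^n$ \cite[Theorem~1.18]{Kie}. We shall reduce the radius of this tube finitely many times.

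Let $q_0:U\to W$ be the projection. Integration along the fibres gives $\omega_i=q_0^*\omega_i+dh_i$ with $h_i|_W=0$. The vector fields on $W$ dual to $\omega_1,\dots,\omega_e$ commute. Composing $q_0$ with their flow for the times $h_1,\dots,h_e$ gives a retraction $q:U\to W$ with $q^*\omega_i=\omega_i$ for $i\le e$. For $i>e$ write $\omega_i=q^*\omega_i+dF_i$ with $F_i|_W=0$. Consider
\[
 F=(q,F_{e+1},\dots,F_r):U\longrightarrow Y=W\times\{|z_{e+1}|,\dots,|z_r|\le p^{-2}\}.
\]
On $Y$, take the sum of $\Xt|_W$ and the Kummer torsors of the $\exp z_i$, the latter placed in the coordinates $i>e$. Its Sen map is an isomorphism, so it is perfectoid by Corollary~\ref{cor:surj}. By Lemma~\ref{lem:closed}, its pullback along $F$ is $\Xt|_U$.

Let $Z$ be the union of the irreducible components of $U\times_YU$ not contained in the diagonal. Suppose $Z$ meets the diagonal. Through a classical point of the intersection passes an irreducible curve in $Z$ not contained in the diagonal. Its normalization gives arcs $\alpha\ne\beta$ with $F\alpha=F\beta$. These are indistinguishable, which is excluded.

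So $Z$ misses the diagonal. It then misses $W\times W$, since $q|_W$ is the identity. As $Z$ is affinoid, it misses $U'\times U'$ for a thinner tube $U'$. Thus $F|_{U'}$ has surjective diagonal and is universally injective. Pullback along a universally injective morphism preserves perfectoid towers \cite[Theorem~3.8]{QY}, which finishes the proof.
\end{proof}

\begin{corollary}\label{cor:equal}
If $X$ is connected, $\dim G=\dim X=d$, and $\Xt$ is perfectoid, then $\theta_{\Xt}$ is surjective.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:rank}, $\theta_{\Xt}$ is an isomorphism somewhere. Then $\Theta\wedge\Theta=0$ forces $\Lie G$ to be abelian. By Lemma~\ref{lem:closed}, near a classical point the torsor reduces to the Kummer torsor of $(\exp F_1,\dots,\exp F_d)$, with Sen map $dF$. As above, separation of arcs makes the germ $F$ injective. It is then finite of degree one onto a smooth germ, hence an isomorphism. So $Z_{d-1}$ has no classical point and is empty.
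\end{proof}

\section{Period matrices and symmetries}\label{sec:period}
Let $x$ be a classical point of a smooth curve, near which $\theta_{\Xt}$ is not identically zero. A \emph{symmetry} is a germ $\sigma$ of an automorphism fixing $x$ such that $\sigma^*\rho=\rho$ near $x$. We show that an approximate symmetry can either be corrected to a symmetry or is broken at finite order.

\subsection{The period matrix}
Inside a disc around $x$ on which $\rho\equiv1\bmod p^c$, choose a circle $\TT$ containing $x$ as $T=1$. Put $t=\log T$ and $D_s=\{|t|\le p^{-s}\}$, where $s$ is always large. Fix a base point $o\in\TT^u$ at which all $T^{1/p^n}$ equal $1$. The pointed universal covers $D_s^u$ map compatibly to $\TT^u$. Implied constants are independent of $s$. Put $\Lambda=B(\Cp)$ and $\Lambda^\partial=B^\partial(\Cp)$, and write $\Lambda\{z\}$ for convergent power series.

Let $f\in\OO(D_s)$ satisfy $f(0)=0$ and $|f|\le p^{-2}$. Choose the roots of $\exp f$ which equal $1$ at $o$. Put $\mathcal L(f)=\log[(\exp f)^\flat]\in B(D_s^u)$ and $\kappa(f)=\kappa_{\exp f}$. Both are $\Zp$-linear in $f$, and we apply them to matrices entrywise. They satisfy
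\[
 \overline{\mathcal L(f)}=f,\qquad|\mathcal L(f)|=O(|f|),\qquad\Delta(\mathcal L(f)/\tau)=0,\qquad g\mathcal L(f)=\mathcal L(f)+\kappa(f)(g)\tau.
\]
We put $\mathbf z=\mathcal L(t)=O(p^{-s})$.

\begin{lemma}\label{lem:rigid}
If $f\in B(D_s^u)$ vanishes at $o$, then $|f|=O(|\Delta f|)$.
\end{lemma}

\begin{proof}
Embed the residue fields of all rank-one points $y$ in one complete algebraically closed field $\Omega$. The open mapping theorem applied to \eqref{eq:FF} gives a constant $C$ with $\dist(f(y),\Qp)\le C|\Delta f|$. For $\delta>C|\Delta f|$, the open sets $\{y:|f(y)-a|<\delta\}$ with $a\in\Qp$ cover the Berkovich spectrum of $D_s^u$. Any two of them are equal or disjoint. The spectrum is connected, so $|f|=\sup_y|f(y)|\le\delta$.
\end{proof}

\begin{lemma}\label{lem:period}
There are $m\ge1$, a matrix $A_1\in M_r(\Lambda\{z\})$ with $A_0:=\overline{A_1(0)}\ne0$, and $P\in\GL_r(B(D_s^u))$ with the following properties. Put $A=z^{m-1}A_1$, and let $\Psi\in\GL_r(\Lambda^\partial\{z\})$ solve $\tau\Psi'+A\Psi=0$ with $\Psi(0)=1$. Then $\Pi=P\Psi(\mathbf z)$ satisfies
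\[
 g(\Pi)=\rho(g)^{-1}\Pi,\qquad\Pi(o)=1,\qquad\Delta\Pi=0.
\]
Moreover, on $D_s^u$ we have $P=1+O(p^{-s})$ and
\begin{equation}\label{eq:theta}
 \Theta=t^{m-1}\bigl(A_0+O(p^{-s})\bigr)dt.
\end{equation}
\end{lemma}

\begin{proof}
Take $P$ from Lemma~\ref{lem:descent} for $B$, and multiply it on the right by $P(o)^{-1}$. The action $v\mapsto U_\gamma\gamma(v)$ of $\gamma\in\Zp$ on $\Lambda\langle T^{\pm1}\rangle^r$ is continuous in the operator norm. For small $\gamma$ it is therefore $\exp(\gamma\nabla)$. By the Leibniz rule, $\nabla=\tau\partial_z+A$ with $z=\log T$ and $A\in M_r(\Lambda\{z\})$.

The solution of $\nabla\Psi=0$ converges over $\Lambda^\partial$, where $\tau$ is invertible. It satisfies $U_\gamma(z)\Psi(z+\gamma\tau)=\Psi(z)$ for small $\gamma$ and $z$. This gives $g(\Pi)=\rho(g)^{-1}\Pi$ on $D_s^u$.

By \eqref{eq:sen}, $\Theta=\bar P\bar A\bar P^{-1}dt$, so $\bar A\ne0$. Let $m-1$ be its order of vanishing, and write $A=z^{m-1}A_1+\tau A_2$. Solve $S'=-A_2S$ in $\GL_r(\Lambda\{z\})$ with $S(0)=1$. Replacing $(P,\Psi,A_1)$ by $(PS(\mathbf z),S^{-1}\Psi,S^{-1}A_1S)$ removes $A_2$.

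Write $\Pi=(\Pi_1,\Pi_2)$. The matrix $\Pi_1^{-1}\varphi(\Pi_2)$ is invariant under $\pi_1(D_s)$. The invariants of $B_1(\TT^u)$ are the constants, because $[\eps]^a-1$ is a unit of $B_1(\Cp)$ for $a\ne0$. Covering $D_s$ by two overlapping circles, we see that the matrix is constant. Its value at $o$ is $1$, so $\Delta\Pi=0$. Hence $\Delta P=O(p^{-s})$. Lemma~\ref{lem:rigid} gives $P=1+O(p^{-s})$, and \eqref{eq:theta} follows.
\end{proof}

\subsection{Orders of contact}
\begin{lemma}\label{lem:contact}
Let $\tilde\sigma\in z\Lambda\{z\}$ have reduction $\sigma$ with $|\sigma'(0)|=1$. Write $\Psi(\tilde\sigma(z))\Psi(z)^{-1}=Q(z)=\sum Q_iz^i$.
\begin{enumerate}
\item If all $Q_i$ lie in $M_r(\Lambda)$, then $\sigma$ is a symmetry.
\item If $n\ge1$ and $Q_i\in M_r(\Lambda)$ for $i<n$, then $\tau Q_n\in M_r(\Lambda)$. Its reduction $b$ satisfies
\begin{equation}\label{eq:contact}
 (\sigma^*\rho)^{-1}\rho=1+\kappa(bt^n)+O(p^{-(n+1)s})\quad\text{on }\pi_1(D_s).
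\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\sigma$ to a pointed automorphism of $D_s^u$. The elements $\sigma^*\mathbf z$ and $\tilde\sigma(\mathbf z)$ have the same reduction, so they differ by $\tau y$ with $y\in B(D_s^u)$ and $y=O(p^{-s})$. The matrices $H_i=\tau^i\Psi^{(i)}\Psi^{-1}$ satisfy $H_{i+1}=\tau H_i'-H_iA$. So they have coefficients in $\Lambda$ and grow at most geometrically on a fixed disc. Taylor's formula gives
\[
 \Psi(\sigma^*\mathbf z)\Psi(\tilde\sigma(\mathbf z))^{-1}=\sum_iH_i(\tilde\sigma(\mathbf z))\,y^i/i!.
\]
Consequently $E=(\sigma^*\Pi)\Pi^{-1}$ equals $P_1Q(\mathbf z)P_2$, where $P_1,P_2$ have entries in $B(D_s^u)$, equal $1$ at $o$, and are $1+O(p^{-s})$. We also have
\[
 E(o)=1,\qquad\Delta E=0,\qquad g(E)=(\sigma^*\rho)(g)^{-1}E\rho(g).
\]
In case (1), $E$ has entries in $B(D_s^u)$. Lemma~\ref{lem:rigid} gives $E=1$, so $\sigma^*\rho=\rho$.

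In case (2), the coefficient of $z^{n-1}$ in $\tau Q'=QA-A(\tilde\sigma)\tilde\sigma'Q$ shows that $\tau Q_n\in M_r(\Lambda)$. The difference $\tau Q_n\mathbf z^n-\mathcal L(bt^n)$ is divisible by $\tau$. Hence
\[
 E=E_0+\mathcal L(bt^n)/\tau+O(p^{-(n+1)s}),
\]
where $E_0$ has entries in $B(D_s^u)$ and $E_0(o)=1$. Applying $\Delta$ and Lemma~\ref{lem:rigid} gives $E_0=1+O(p^{-(n+1)s})$. Evaluating $g(E)$ at $o$ gives \eqref{eq:contact}.
\end{proof}

Fix a matrix entry $\lambda$ with $|\lambda(A_0)|=|A_0|$.

\begin{proposition}\label{prop:normal}
Let $\zeta\in\mu_m$. The rotation $t\mapsto\zeta t$ satisfies $\zeta^*\rho=\rho+O(p^{-(m+1)s})$ on $\pi_1(D_s)$. Moreover, there is a germ $\sigma_\zeta=\zeta t+O(t^2)$ for which one of the following holds.
\begin{enumerate}
\item $\sigma_\zeta$ is a symmetry.
\item $\sigma_\zeta$ satisfies \eqref{eq:contact} with an integer $n=n_\zeta>m$ and a matrix $b=b_\zeta\ne0$ such that $\lambda(b_\zeta)=0$.
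\end{enumerate}
\end{proposition}

\begin{proof}
Lift $\zeta$ to $\tilde\zeta\in\Lambda$. We seek $\tilde\sigma=\tilde\zeta z(1+v)^{1/m}$ with $v=\sum_{j\ge1}v_jz^j$ and $v_j\in\Lambda$. Since $\Psi=1-A_1(0)z^m/(m\tau)+\cdots$, we have
\[
 Q=1-\frac{\tilde\zeta^m(1+v)-1}{m\tau}A_1(0)z^m+z^{m+1}f(z,v),
\]
where $f$ is a convergent series in two variables over $\Lambda^\partial$. As $\tau$ divides $\tilde\zeta^m-1$, the $Q_i$ with $i\le m$ lie in $M_r(\Lambda)$. Taking $v=0$ and $n=m+1$ in Lemma~\ref{lem:contact} proves the first assertion.

Suppose $v_1,\dots,v_{j-1}$ have been chosen so that $Q_i\in M_r(\Lambda)$ for $i<m+j$. The coefficient $f_j$ of $z^j$ in $zf(z,v(z))$ depends only on these choices, and
\[
 \tau Q_{m+j}=\tau f_j-\tilde\zeta^mv_jA_1(0)/m.
\]
By Lemma~\ref{lem:contact}, $\tau f_j\in M_r(\Lambda)$. The surjection $\Lambda\to\Cp$ is open. So we can choose $v_j$ with $|v_j|\le C|f_j|$, where $C$ is independent of $j$, such that $b=\overline{\tau Q_{m+j}}$ has $\lambda(b)=0$. If $b\ne0$, we stop and are in case (2). Otherwise $Q_{m+j}\in M_r(\Lambda)$, and we continue.

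Suppose that we never stop. Let $f$ have Gauss norm $M$ on a small bidisc of radius $\eta$, and choose $0<\delta\le\eta$ with $CM\delta\le\eta$. Induction gives $|f_j|\delta^j\le M\delta$ and $|v_j|\delta^j\le\eta$. So $v$ converges, and Lemma~\ref{lem:contact}(1) puts us in case (1).
\end{proof}

\begin{lemma}\label{lem:fold}
If there is a nontrivial symmetry at $x$, then near $x$ the torsor is a pullback along $t'\mapsto t'^e$, for some coordinate $t'$ and some $e\ge2$ dividing $m$.
\end{lemma}

\begin{proof}
A symmetry $\sigma$ preserves $\Theta$, so $\sigma'(0)^m=1$ by \eqref{eq:theta}. Suppose $\sigma=t+at^j+\cdots$ with $j\ge2$ and $a\ne0$. For a lift of the same shape, Lemma~\ref{lem:contact}(2) applies with $n=m+j-1$ and $b=-aA_0$. The character $\kappa(bt^n)$ has size comparable to $p^{-ns}$ on $\pi_1(D_s)$, since $\exp$ has finite radius of convergence. This contradicts \eqref{eq:contact}. So the symmetries embed in $\mu_m$.

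A symmetry of order $e$ becomes a rotation after averaging the coordinate. Isomorphisms of torsors which are the identity at $x$ are unique. They therefore define an action of $\mu_e$ on the torsor over a small disc, trivial on the central fibre. The quotient is a torsor over the quotient disc, and its pullback is $\Xt$.
\end{proof}

\section{Perfectoid torsors over curves}
This section proves the main theorem.

\begin{theorem}\label{thm:curve}
For a compact $p$-adic Lie torsor over a smooth curve, conditions \textup{(1)}, \textup{(2)} and \textup{(3)} of Theorem~\ref{A} are equivalent.
\end{theorem}

Until the final proof we keep the notation of Section~\ref{sec:period}, and \emph{assume that there is no nontrivial symmetry at $x$}. Fix $L\ge\max(c,k_0)$. Choose $s_0$ so large that, on $D=D_{s_0}$, the representation takes values in $G_L$, the error in \eqref{eq:theta} is at most $p^{-k_0}|A_0|$, and $|\lambda(A_0)t^m/m|\le p^{-2}$. We replace $\Xt$ by the $G_L$-torsor of $\rho$ over $D$, and put
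\[
 X_N=\Xt/G_N,\qquad\mathcal A=\bigcup_N\OO(X_N),\qquad\mathcal E=\mathcal A[1/t].
\]
Proposition~\ref{prop:chart}, with the chart $\exp(\lambda(A_0)t^m/m)$ and $\nu=0$, shows that
\begin{equation}\label{eq:annulus}
 \text{the tower is affinoid perfectoid over every annulus }p^{-s}\le|t|\le p^{-s_0}.
\end{equation}
By Lemma~\ref{lem:split} and \eqref{eq:theta}, there is an integer $c_0$ such that $\rho\equiv1\bmod p^{N(s)}$ on $D_s$ for large $s$, where $N(s)=\lfloor ms\rfloor-c_0$.

Write $|\cdot|_s$ for the supremum norm above the circle $S_s=\{|t|=p^{-s}\}$. For a function $f$ on a finite \'etale cover of a disc, $\lg|f|_s$ is convex and nonincreasing in $s$. Indeed, it is $\max_i\frac1i\lg|c_i|_s$, where the $c_i$ are the coefficients of the characteristic polynomial. For a form on such a cover put
\[
 \|f\,dt\|_{N,s}=p^{(m-1)s-N}|f|_s.
\]

\subsection{Traces and residues}
For a torsor $Y\to S_s$ under a finite group, let $\delta_s(Y)$ be the norm of the trace above the Gauss point. On a disc where $\rho\equiv1\bmod p^k$, with $0\le k\le N$, let $X_{N,k}^\lambda$ be the quotient of $X_{N+k}$ by left multiplication by the matrices $1+p^Ne$ with $\lambda(e)=0$. These matrices commute with $\rho$ modulo $p^{N+k}$. Note that $X_{N,0}^\lambda=X_N$.

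\begin{lemma}\label{lem:different}
Uniformly in $N$, $k$ and $s$, we have
\[
 \delta_s(X_{N,k}^\lambda)=O(p^{ms-N-k}),\qquad\delta_{s_0}(X_N)^{-1}=O(p^N).
\]
\end{lemma}

\begin{proof}
Let $F'/F$ be an extension of completed residue fields above the Gauss point. The field $F$ is stable with divisible value group, and its residue field has $p$-rank one. So $F'$ has an orthonormal basis of powers of an element $z$, with minimal polynomial $\Phi$. By Euler's formula for the dual basis, $\delta:=\delta_s(Y)=|\Phi'(z)|$, and the trace dual of the unit ball is the ball of radius $\delta^{-1}$.

We have $t\partial_tz=-(t\partial_t\Phi)(z)/\Phi'(z)$. If $\delta<1$, the numerator has absolute value $1$; otherwise the differentials of the residue field of $F'$ over $\overline{\mathbb F}_p$ would have dimension two. In all cases, therefore, $\|t\partial_t\|=\delta^{-1}$ on $F'$.

Taylor's formula now shows that $Y$ splits over every disc of radius $r=p^{-s-2}\delta$ in $S_s$. For $Y=X_{N,k}^\lambda$, apply Lemma~\ref{lem:kummer} with $u=1$ on such a disc. It gives $rp^{-(m-1)s}|A_0|\le p^{c-N-k}$, which is the first estimate. By Lemma~\ref{lem:split}, $X_N$ splits over every disc of radius $p^{-N-O(1)}$ in $S_{s_0}$. Cauchy's inequality gives $\|t\partial_t\|=O(p^N)$, which is the second.
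\end{proof}

\begin{lemma}\label{lem:forms}
Let $\ell:\mathcal E\to\Cp$ be linear and zero on $\mathcal A$, with $|\ell(b)|\le|b|_{s_0}$. There are trace-compatible forms $\omega_N=f_N\,dt$ on $X_N$ above $|t|<p^{-s_0}$ such that, for $s>s_0$ and $b\in\OO(X_N)[1/t]$,
\[
 |f_N|_s=O(p^N),\qquad|\ell(b)|=O\bigl(\|\omega_N\|_{N,s}\,|b|_s\bigr).
\]
The constants are independent of $\ell$, $N$, $s$ and $b$.
\end{lemma}

\begin{proof}
For $b\in\OO(X_N)$, the series $\sum_{i\ge0}\ell(bt^{-i-1})t^i$ is bounded by $p^{s_0}|b|_{s_0}$ on the open disc. It is $\OO(D)$-linear in $b$, because $\ell$ kills $\mathcal A$. The trace pairing is perfect, so the series equals $\Tr(bf_N)$ for a unique $f_N$. Thus $\ell(b)=\operatorname{Res}_{t=0}\Tr(b\omega_N)$ on $\OO(X_N)[1/t]$, and the $\omega_N$ are trace-compatible. Lemma~\ref{lem:different} gives the bound on $\ell(b)$.

By approximating and clearing denominators, choose $b_i\in\OO(X_N)$ forming an orthonormal basis above the Gauss point of $D$. The dual basis $b_i^\vee$ is meromorphic, with norm $O(p^N)$ above that point by Lemma~\ref{lem:different}. By continuity, the same bound holds above the Gauss point of $S_s$ for $s$ close to $s_0$. Since $f_N=\sum\Tr(b_if_N)b_i^\vee$, we get $|f_N|_s=O(p^N)$ for these $s$, and hence for all $s>s_0$.
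\end{proof}

\subsection{Interpolation on a Kummer cover}
\begin{lemma}\label{lem:interp}
Fix $a>0$. Let $K\ge1$ and $k\ge mK+3$ be integers. Let $v_i\in\TT(\Cp)$ be fewer than $m$ points with $|v_i-1|\ge p^{-K}$. There is $\chi\in\Cp\langle w^{\pm1}\rangle$ with $|\chi|=O(p^{amK})$ such that
\[
 \chi(w)=1+O(p^{-a(k-mK)})\ \text{ if }w^{p^k}=1,\qquad\chi(w)=O(p^{-a(k-mK)})\ \text{ if }w^{p^k}=v_i.
\]
The constants depend only on $p$ and $a$.
\end{lemma}

\begin{proof}
Put $R=\Cp\langle v^{\pm1/p^\infty}\rangle$ and $f=(v-1)\prod(v-v_i)$. On $U=\{|f|\le p^{-mK-1}\}$, some factor of $f$ has absolute value at most $p^{-K-1/m}$. So the indicator function $\iota$ of $|v-1|<p^{-K}$ is an idempotent on $U$.

Take $h$ from (P3) for $f$ and $k$. Then $U=\{|h|\le p^{-mK-1}\}$. Up to an arbitrarily small error, $\iota$ is a finite sum $\sum_{j\ge0}b_j(h/p^{mK+1})^j$ with $j\in\Z[1/p]$, $b_j\in R$ and $|b_j|\le p$. Let $\chi_\infty\in R$ be the sum of the terms with $j\le a$. Its norm is $O(p^{amK})$.

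On the discs of radius $p^{2-k}$ around $1$ and the $v_i$, we have $|h|\le p^{2-k}$. Hence $\chi_\infty-\iota=O(p^{-a(k-mK)})$ there. These discs have depth at most $k-2$, so $\|R_k\|\le p$ over them by Lemma~\ref{lem:trace}. Also $\|R_k\|=1$ on $R$. Take $\chi=R_k\chi_\infty$ and $w=v^{1/p^k}$.
\end{proof}

\subsection{Growth of trace-compatible forms}
\begin{proposition}\label{prop:growth}
For the forms of Lemma~\ref{lem:forms}, with $s$ running over the integers,
\[
 \alpha:=\limsup_{s\to\infty}\frac1s\lg\|\omega_{N(s)}\|_{N(s),s}\le0.
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:forms} gives $\alpha\le m-1$. Suppose $\alpha>0$. By convexity and Lemma~\ref{lem:forms}, for integers $s'\to\infty$,
\begin{equation}\label{eq:upper}
 \lg\|\omega_{N(s')}\|_{N(s'),s}\le\alpha s+o(s')\qquad\text{uniformly for }s_0<s\le s'.
\end{equation}

We regard a form $\omega$ on $X_N$ over $D_s$ as a family of forms $\omega(h)$ on $D_s^u$, indexed by $h\in G_L/G_N$, with $g(\omega(h))=\omega(\rho(g)h)$. For a pointed automorphism $\sigma$, the family $\sigma^*\omega(h)$ satisfies the same rule for $\sigma^*\rho$. When $N=N(s)$, each $\omega(h)$ is a form on $D_s$ itself.

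For $\mathbf a=(a_\zeta)\in\Cp^{\mu_m}$, put $\omega^{\mathbf a}_s=\sum a_\zeta\,\zeta^*\omega_{N(s)}$ on $D_s$. Call $\mathbf a$ a \emph{relation} if
\[
 \limsup_{s\to\infty}\frac1s\lg\|\omega^{\mathbf a}_s\|_{N(s),s}<\alpha.
\]
Translates of relations under $\mu_m$ are relations. A vector with exactly one nonzero entry is not a relation. Take $\sigma_1=\mathrm{id}$ and $n_1=\infty$. For $\zeta\ne1$ we are in case (2) of Proposition~\ref{prop:normal}. Replacing the rotations by the $\sigma_\zeta$ changes $\omega_s^{\mathbf a}$ by $O(p^{-s})$ times the norm of $\omega_{N(s)}$. So it does not change the set of relations.

\emph{Step 1. The vector $(1,\dots,1)$ is a relation.}
By Proposition~\ref{prop:normal}, $\sum\zeta^*\omega_{N(s)}$ is a form on $X_{N(s)}$ over the larger disc $D_{s_1}$, where $s_1=ms/(m+1)+O(1)$. On every sheet it is divisible by $t^{m-1}$. Its norm $\|\cdot\|_{N(s),s}$ is therefore at most its norm $\|\cdot\|_{N(s),s_1}$. By \eqref{eq:upper}, the limit superior is at most $\alpha m/(m+1)$.

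Now choose a nonzero relation $\mathbf a$ of minimal support, translated so that $a_1\ne0$. Its support is not $\{1\}$. So $n=\min\{n_\zeta:a_\zeta\ne0\}$ is finite, and $n>m$. Below, $\zeta$ runs over the support. Let $\mathbf a'$ be the restriction of $\mathbf a$ to the set where $n_\zeta>n$. It is nonzero and has smaller support. We reach a contradiction by proving that $\mathbf a'$ is a relation.

\emph{Step 2. An auxiliary form.}
Reset $b_\zeta=0$ when $n_\zeta>n$, so that \eqref{eq:contact} holds with exponent $n$ for every $\zeta$. Choose an integral form $\lambda'$ which does not vanish on any nonzero $b_\zeta$. For a large integer $s$, put
\[
 s_-=\Bigl(1-\frac1{8mn}\Bigr)s,\qquad N=ns_--O(1),\qquad k=\frac{s_-}2+O(1).
\]
Here the integer $N$ is chosen so that $|b_\zeta t^n/p^N|\le p^{-2}$ on $D_{s_-}$. The integer $k$ is chosen so that $N'=N+k$ equals $N(s_+)$ for an integer $s_+$. Then $N\ge N(s)$, $k\le N$, $s<s_+$ and $s_+=O(s)$.

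On $D_{s_-}$ we have $\rho\equiv\sigma_\zeta^*\rho\equiv1\bmod p^k$. Put $\kappa_\zeta=\kappa(b_\zeta t^n/p^N)$, so that $\lambda(\kappa_\zeta)=0$. By \eqref{eq:contact}, for $e\in M_r(\Z/p^k)$,
\begin{equation}\label{eq:shift}
 (\sigma_\zeta^*\rho)(g)\,(1+p^Ne)\equiv\bigl(1+p^N(e-\kappa_\zeta(g))\bigr)\rho(g)\pmod{p^{N'}}.
\end{equation}
Let $w_\zeta$ be the $p^k$-th root of $v_\zeta=\exp(\lambda'(b_\zeta)t^n/p^N)$ on $D^u_{s_-}$ which equals $1$ at $o$. Then $g(w_\zeta)=\eps_k^{\lambda'(\kappa_\zeta(g))}w_\zeta$. For $\chi\in\Cp\langle w^{\pm1}\rangle$ define
\[
 \Xi(h)=\sum_\zeta a_\zeta\sum_{\substack{e\in M_r(\Z/p^k)\\ \lambda(e)=0}}\chi\bigl(\eps_k^{-\lambda'(e)}w_\zeta\bigr)\,\sigma_\zeta^*\omega_{N'}\bigl((1+p^Ne)h\bigr).
\]
Using \eqref{eq:shift} and the substitution $e\mapsto e+\kappa_\zeta(g)$, we find $g(\Xi(h))=\Xi(\rho(g)h)$. So $\Xi$ is a form on $X_{N'}$ over $D_{s_-}$.

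\emph{Step 3. A bound for $\Xi$, uniform in $\chi$.}
At the outer radius, \eqref{eq:upper} gives
\[
 \lg\|\Xi\|_{N',s_-}\le\lg|\chi|+\alpha s_-+o(s).
\]
On $D_{s_+}$ we have $w_\zeta=\exp(\lambda'(b_\zeta)t^n/p^{N'})=1+O(p^{-s_+})$, because $n>m$. So there
\[
 \Xi(h)=\sum_e\chi\bigl(\eps_k^{-\lambda'(e)}\bigr)\,\omega^{\mathbf a}_{s_+}\bigl((1+p^Ne)h\bigr),
\]
up to $O(p^{-s_+}|\chi|)$ times the norm of $\omega_{N'}$. As $\mathbf a$ is a relation, there is a fixed $\beta<\alpha$ such that $\lg\|\Xi\|_{N',s_+}\le\lg|\chi|+\beta s_+$ for large $s$. Put $\gamma=(\alpha-\beta)/(8mn)$, so that $(\alpha-\beta)(s-s_-)=\gamma s$. Convexity on $[s_-,s_+]$ yields
\begin{equation}\label{eq:Xi}
 \lg\|\Xi\|_{N',s}\le\lg|\chi|+(\alpha-\gamma)s+o(s).
\end{equation}

\emph{Step 4. Removing the terms with $n_\zeta=n$.}
Consider the following form on $X_{N,k}^\lambda$:
\[
 \eta(h)=\sum_{n_\zeta>n}a_\zeta\sum_{\lambda(e)=0}\sigma_\zeta^*\omega_{N'}\bigl((1+p^Ne)h\bigr).
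\]
Fix a classical point $t_0\in S_s$. If $n_\zeta>n$, then $v_\zeta(t_0)=1$. If $n_\zeta=n$, then $|v_\zeta(t_0)-1|\ge p^{-K}$ with $K=n(s-s_-)+O(1)$. Thus $mK=s/8+O(1)$ and $k-mK\ge s/4$.

Take $\chi$ from Lemma~\ref{lem:interp}, with $a=4\gamma$ and the points $v_\zeta(t_0)$ for $n_\zeta=n$. Then $\lg|\chi|\le\gamma s/2+O(1)$. Above $t_0$, the forms $\Xi$ and $\eta$ differ by $O(p^{-\gamma s})$ times the norm of $\omega_{N'}$ over $S_s$. All constants are independent of $t_0$. So \eqref{eq:upper} and \eqref{eq:Xi} give
\[
 \lg\|\eta\|_{N',s}\le(\alpha-\gamma/2)s+o(s).
\]

By trace compatibility, the trace of $\eta$ to $X_{N(s)}$ is $\sum_{n_\zeta>n}a_\zeta\sigma_\zeta^*\omega_{N(s)}$. The cover $X_{N(s)}$ splits over $S_s$, so this trace has norm $O(p^{ms-N'})$ by Lemma~\ref{lem:different}. Hence
\[
 \Bigl\|\sum_{n_\zeta>n}a_\zeta\sigma_\zeta^*\omega_{N(s)}\Bigr\|_{N(s),s}=O\bigl(\|\eta\|_{N',s}\bigr).
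\]
Thus $\mathbf a'$ is a relation, which is the required contradiction.
\end{proof}

\subsection{Perfectoidness on the curve}
For $b\in\mathcal E$ put $\dist(b)=\inf_{f\in\mathcal A}|b-f|_{s_0}$.

\begin{proposition}\label{prop:dist}
For $b\in\mathcal E$ and $s>s_0$, we have $\dist(b)\le|b|_s$.
\end{proposition}

\begin{proof}
Let $\ell$ be as in Lemma~\ref{lem:forms}. Fix $s$ and let the integer $s'$ tend to infinity. Convexity on $(s_0,s']$ and Proposition~\ref{prop:growth} bound $\limsup_{s'}\|\omega_{N(s')}\|_{N(s'),s}$ by a constant independent of $s$ and $\ell$. Hence $|\ell(b)|=O(|b|_s)$. The normed space $(\mathcal E,|\cdot|_{s_0})$ is of countable type. By the Hahn--Banach theorem for such spaces, some $\ell$ satisfies $|\ell(b)|\ge\dist(b)/p$. So there is a constant $C$ with
\begin{equation}\label{eq:weak}
 \dist(b)\le C|b|_s\qquad(b\in\mathcal E,\ s>s_0).
\end{equation}

To remove $C$, suppose $|b|_s\le1$. Take $\delta>0$ in $\Z[1/p]$ and $s'>s$. Let $R$ be the perfectoid algebra over the annulus $p^{-s'}\le|t|\le p^{-s_0}$ given by \eqref{eq:annulus}. The ring $\mathcal E$ is dense in $R$. By (P3), there is a unit $u\in R$ with $p$-power roots such that $|u|=p^s|t|$ at every point.

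The circle $S_s$ cuts the annulus into an outer and an inner part. Almost acyclicity gives $u^{-\delta}b=b_1+b_2$ over $S_s$, with $b_1$ on the outer part and $b_2$ on the inner part, both of norm at most $p^\delta$. The functions $u^\delta b_1$ and $b-u^\delta b_2$ glue to $b'\in R$, and
\[
 |b'|_{s_0}\le p^{\delta+\delta(s-s_0)},\qquad|b-b'|_{s'}\le p^{\delta-\delta(s'-s)}.
\]
By density we may take $b'\in\mathcal E$. Then $\dist(b)\le\max(|b'|_{s_0},C|b-b'|_{s'})$ by \eqref{eq:weak}. Let $s'\to\infty$, and then $\delta\to0$.
\end{proof}

\begin{corollary}\label{cor:disc}
The tower over $D$ is affinoid perfectoid.
\end{corollary}

\begin{proof}
Let $f\in\OO(X_N)^\circ$. For large $s$, the cover $X_N$ splits over $D_s$, and $f$ is constant modulo $p$ on each sheet. Functions on $X_N$ are dense in the functions on its restriction to $D_s$. So some $g_0\in\mathcal A$ satisfies $|g_0^p-f|_s\le p^{-1}$.

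By \eqref{eq:annulus}, some $g_1\in\mathcal E$ satisfies $|g_1^p-f|\le p^{-1}$ over $p^{-s}\le|t|\le p^{-s_0}$. Then $|g_1-g_0|_s\le p^{-1/p}$. Proposition~\ref{prop:dist} gives $g\in\mathcal A$ with $|g-g_1|_{s_0}\le p^{-1/(2p)}$. Hence $|g^p-f|_{s_0}\le p^{-1/2}$. Since $|\cdot|_{s_0}$ is the supremum norm on $\mathcal A$, (P1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
The implication (1)$\Rightarrow$(2) is Theorem~\ref{thm:nec}. For a pullback along $t\mapsto t^e$, the arcs $t$ and $\zeta t$ with $\zeta\in\mu_e$ are indistinguishable. This proves (2)$\Rightarrow$(3).

Assume (3). The Sen map cannot vanish identically near a classical point. Otherwise the torsor would be trivial near it by Lemma~\ref{lem:split}, and hence a pullback. By Theorem~\ref{thm:rank}, the zeros of the Sen map therefore form a discrete set of classical points. At each zero, Lemma~\ref{lem:fold} excludes nontrivial symmetries. So the tower is affinoid perfectoid over a disc around it, by Corollary~\ref{cor:disc}. Corollary~\ref{cor:surj} gives such a neighbourhood of every other point. Thus $\Xt$ is perfectoid.
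\end{proof}

\end{document}
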